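\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title{Taut foliations near the longitude of a knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every irreducible rational homology solid torus of positive genus, all slopes close to the longitude, other than possibly the longitude itself, are realized by taut foliations. This extends a theorem of Li and Roberts from knots in $S^3$ to knots in arbitrary rational homology spheres. For knots in $S^3$, we prove their conjecture that every slope in $(-1,1)$ is realized, provided that the complement of some minimal genus Seifert surface contains an essential product disk. This includes all composite knots and all cable knots.
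\end{abstract}

\maketitle

\section{Introduction}

All foliations in this paper have codimension one and are transversely oriented. A foliation is \emph{taut} if each leaf meets a closed transversal. A closed 3-manifold with a taut foliation has infinite fundamental group \cite{No} and is not a Heegaard Floer L-space \cite{OS,Bo,KR}. The L-space conjecture \cite{BGW,J3} predicts that three properties of an irreducible rational homology sphere are equivalent: it has a taut foliation, it is not an L-space, and its fundamental group is left-orderable. We construct taut foliations in Dehn fillings.

Let $M$ be a compact, connected, oriented, irreducible 3-manifold with $\partial M$ a torus and $b_1(M)=1$. Let $\lambda$ be its \emph{longitude}, the slope that is trivial in $H_1(M;\mathbb Q)$. A slope $s$ is \emph{realized} if $M$ has a taut foliation that meets $\partial M$ transversely in a linear foliation of slope $s$. For rational $s$, capping the boundary circles with disks gives a taut foliation of the filling $M(s)$.

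If $M$ is the exterior of a nontrivial knot in $S^3$, then $\lambda$ is realized by a theorem of Gabai \cite{G3}, and Li and Roberts \cite{LR} proved that all nearby rational slopes are realized as well. Their argument needs a sutured manifold hierarchy that ends in a product and meets $\partial M$ only in longitudes. Gabai obtained such a hierarchy using thin position in $S^3$. More recently, Massoni \cite{Ma} reached the same kind of conclusion for any knot transverse to a taut foliation, and Massoni and Zung \cite{MZ} developed a structure theory for the slopes of foliations transverse to a fixed flow. Both \cite{LR} and \cite{Ma} apply to $M$ when $M(\lambda)$ has a taut foliation transverse to the core of the filling. In general there is no such foliation, and we show that none is needed.

Say that $M$ has \emph{positive genus} if it contains no planar surface whose boundary is a nonempty union of coherently oriented essential curves in $\partial M$. A connected surface with such a boundary represents a generator of $H_2(M,\partial M)$. So the exterior of a nontrivial null-homologous knot in a rational homology sphere has positive genus.

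\begin{theorem}\label{Tmain}
Let $M$ be a compact, connected, oriented, irreducible 3-manifold with $\partial M$ a torus and $b_1(M)=1$. If $M$ has positive genus, then $\lambda$ has a neighborhood $U$ in the circle of slopes such that every slope in $U\setminus\{\lambda\}$ is realized. In particular, $M(s)$ has a taut foliation for every rational $s\in U\setminus\{\lambda\}$.
\end{theorem}

With Gabai's theorem on the slope $0$, this contains the theorem of \cite{LR}. The genus hypothesis cannot be dropped: for the orientable twisted $I$-bundle over the Klein bottle, every filling other than $M(\lambda)$ has finite fundamental group or is $\R P^3\#\R P^3$. Nor can $\lambda$ be included. Take a knot that generates $H_1(S^1\times S^2)$ and is not isotopic to $S^1\times\{*\}$. Its exterior satisfies the hypotheses, but $\lambda$ is not realized, because a taut foliation of $S^1\times S^2$ is a foliation by spheres.

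\begin{corollary}\label{Corder}
Let $k$ be a nontrivial knot with irreducible exterior $M$ in an integer homology sphere. For all sufficiently large $|n|$, the manifold $M(1/n)$ has a taut foliation and left-orderable fundamental group.
\end{corollary}

\begin{proof}
Theorem~\ref{Tmain} gives the foliation. An integer homology sphere with a taut foliation has left-orderable fundamental group \cite{CD,BB}.
\end{proof}

Theorem~\ref{Tmain} gives no estimate for the size of $U$. For knots in $S^3$, the following is expected, and the two trefoils show that it would be sharp.

\begin{conjecture}[Li and Roberts \cite{LR}]\label{Conj}
For every nontrivial knot in $S^3$, all rational slopes in $(-1,1)$ are realized.
\end{conjecture}

Roberts \cite{R1,R2} proved this for hyperbolic fibered knots. Larger intervals are known for special families, such as positive braid closures \cite{Kr,Nie} and composite knots whose summands satisfy further conditions \cite{DR}. We do not prove the conjecture in general, but we extend Roberts' theorem to knots for which a single arc of the Seifert surface can be pushed through its complement. Call a product disk in the complement of a Seifert surface $S$ \emph{essential} if the two arcs in which it meets $S$ are essential in $S$.

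\begin{theorem}\label{Tdisk}
Suppose that a knot $k\subset S^3$ has a minimal genus Seifert surface whose complementary sutured manifold contains an essential product disk. Then every rational slope in $(-1,1)$ is realized. If $k$ is prime, then so is every rational slope in at least one of $(-\infty,1)$ and $(-1,\infty)$.
\end{theorem}

\begin{corollary}
Conjecture~\ref{Conj} holds for all composite knots, all cable knots, and all knots of unknotting number one.
\end{corollary}

\begin{proof}
For a composite knot, take a boundary connected sum of minimal genus surfaces. The summing annulus gives the disk. A cable knot has a minimal genus surface that meets the cable space in a fiber, and an essential arc of this fiber with both ends on $k$ sweeps out the disk. A knot of unknotting number one has a minimal genus surface with a plumbed Hopf band \cite{Ko,ST}, and the product disk of the band is essential.
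\end{proof}

The last case overlaps with work of Dasbach and Li \cite{DL}, who built laminar branched surfaces from particular product disks of this kind.

The proof of Theorem~\ref{Tmain} treats the two sides of $\lambda$ with different foliations. The main point is to let the decomposing surfaces run across the boundary sutures, but only in one direction. Positive genus guarantees that such a hierarchy can always be continued. It yields a foliation whose boundary holonomy moves no point downward. We then remove the fixed points of the holonomy by shearing along strips that end on curves with attracting holonomy. This second step uses the cutting and regluing of Gabai \cite{G4}, the sawblades of Calegari and Dunfield \cite{CD}, and the idea from \cite{ET} that attracting holonomy makes a foliation flexible. It is close in spirit to \cite{Ma,MZ}, but it does not use contact structures. Theorem~\ref{Tdisk} is proved in Section~\ref{Sdisk} by Roberts' method of arc sequences.

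\section{Foliated bundles and laminar branched surfaces}

Our foliations are only assumed to be continuous. By \cite{Ca} they can be isotoped to have smooth leaves, and we do this without comment. Leaves are oriented by their transverse orientation. A noncompact leaf always meets a closed transversal, so a foliation of $M$ that has no closed leaf and is linear on $\partial M$ is taut.

Let $P$ be a compact connected oriented surface with nonempty boundary. A \emph{foliated bundle} is a foliation of $P\times I$ transverse to the $I$-fibers, with $P\times\partial I$ as leaves. It is determined by an action of $\pi_1(P)$ on $I$, and each of its leaves projects onto $P$.

\begin{lemma}\label{Lbundle}
The holonomies $h_1,\dots,h_m$ of a foliated bundle around the components of $\partial P$ can be prescribed in each of the following cases.
\begin{enumerate}
\item One of the $h_i$ is left unspecified.
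\item $h_1\cdots h_m=\id$.
\item $P$ has positive genus. In this case we may also arrange that every interior leaf accumulates on both components of $P\times\partial I$.
\end{enumerate}
\end{lemma}

\begin{proof}
The only condition is that $h=h_1\cdots h_m$ be the product of the commutators of the handles. This gives (1) and (2). For (3), choose a homeomorphism $a$ with $a(x)>\max\{x,h^{-1}(x)\}$ on $(0,1)$. Both $a$ and $ha$ move every interior point up, so $ha=bab^{-1}$ for some $b$. Use $a$ and $b$ on one handle and the identity on the others.
\end{proof}

Branched surfaces are needed only in Section~\ref{Sdisk}. A disk sector of a branched surface $B$ is a \emph{sink disk}, or a \emph{half sink disk} if it meets $\partial M$, when the branch direction points into it along all of its branch arcs. Following \cite{L1,L2}, $B$ is \emph{laminar} if it has no such sector and is essential in the usual sense. The latter means that $\partial_hN(B)$ is incompressible and $\partial$-incompressible, with no component a sphere or a properly embedded disk; that $M\setminus\Int N(B)$ is irreducible and has no monogon; and that $B$ contains no Reeb branched surface.

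\begin{theorem}[Li {\cite[Theorem 2.2]{L2}}]\label{TLi}
Let $M$ be orientable and irreducible, with $\partial M$ an incompressible torus. Let $B$ be a laminar branched surface that carries no torus, such that $\partial M\setminus\partial B$ is a union of bigons. If $\partial B$ fully carries curves of rational slope $s$, then $B$ fully carries a lamination whose boundary consists of circles of slope $s$.
\end{theorem}

\section{Sutured manifold decompositions}

We use the terminology of \cite{G1,G2}. Let $\mathcal S$ be the class of connected taut sutured manifolds $(N,\gamma)$ such that $H_2(N)=0$ and $\gamma$ is a nonempty union of annuli. Such a manifold has connected boundary and is balanced. We orient the core of each annulus as its suture.

A decomposing surface $T$ is \emph{groomed} if its intersection with each component $V$ of $R(\gamma)$ is either a possibly empty union of parallel, coherently oriented, nonseparating circles, or a union of arcs that meets each component of $\partial V$ always with the same sign. Horizontal surfaces are groomed.

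\begin{theorem}[Gabai {\cite[Lemma 0.7]{G2}}]\label{TGabai}
If $(N,\gamma)\in\mathcal S$, then every nonzero class in $H_2(N,\partial N)$ is represented by a groomed surface that gives a taut decomposition.
\end{theorem}

Closed components of this surface are null-homologous, and we discard them. Decompositions along horizontal surfaces, incompressible product annuli and product disks are also taut \cite{G1}. In all these cases the surface has no closed component, so $H_2$ remains zero, and the components of the result lie in $\mathcal S$.

We need a complexity that decreases whichever class we choose. Let $r(N)\ge1$ be the rank of the sutured Floer homology of $(N,\gamma)$. Recall that $N$ is \emph{reduced} if every incompressible product annulus is parallel to a suture, and \emph{horizontally prime} if every horizontal surface is parallel to $R_+(\gamma)$ or $R_-(\gamma)$.

\begin{theorem}[Juh\'asz \cite{J1,J2}]\label{TJuhasz}
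Let $(N,\gamma)\in\mathcal S$.
\begin{enumerate}
\item Finitely many disjoint incompressible product annuli decompose $N$ into reduced pieces, each with $r\le r(N)$.
\item If $N$ is not horizontally prime, a horizontal surface decomposes it into pieces with $r<r(N)$.
\item If $N$ is reduced, horizontally prime and not a product, then a taut decomposition along a groomed surface without closed components, in any nonzero class, gives pieces with $r<r(N)$.
\end{enumerate}
\end{theorem}

These are the ingredients of the depth bound in \cite{J2}. Part (2) holds because $r$ is multiplicative under horizontal decomposition and equals $1$ only for products. Part (3) holds because the sutured Floer polytope then has full dimension, while a decomposition retains only the $\mathrm{Spin}^c$ structures on one face.

\subsection{Decompositions determine foliations}\label{Sspiral}

A \emph{foliation of} $(N,\gamma)$ has the components of $R(\gamma)$ as leaves, with their given normal orientations, and meets each annulus of $\gamma$ transversely in the suspension of a homeomorphism of $I$. This homeomorphism, taken in the direction of the suture, is the \emph{holonomy} of the annulus.

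Suppose that $(N,\gamma)\overset{T}{\rightsquigarrow}(N',\gamma')$ and that $(N',\gamma')$ has a foliation. We recall how Gabai \cite{G1} passes to a foliation of $(N,\gamma)$. First reglue the two copies of $T$. The resulting foliation is tangent to $R(\gamma)$ except near each component $c$ of $\partial T\cap R(\gamma)$, where a part $c\times I$ of $\gamma'$ forms a \emph{step}. On one side of $c$, the \emph{inner side}, the boundary leaf continues into $N$ along $T$. Let $P$ be a component of $R(\gamma)$ cut along $\partial T$. To \emph{attach a slab} over $P$ is to glue on a foliated bundle $P\times I$, along $P\times\{0\}$ and along those steps that have $P$ on their inner side. This does not change the manifold up to homeomorphism.

Let $V$ be a component of $R(\gamma)$ that meets $T$ as in the definition of a groomed surface, with $T\cap V\neq\emptyset$. Each piece $P$ of $V$ has a boundary circle on which the steps impose no holonomy. Indeed, if $T\cap V$ consists of circles, then $P$ lies on the outer side of one of them. If it consists of arcs, then some circle of $\partial P$ contains an arc, and over that circle the foliation is prescribed only on disjoint rectangles. So by Lemma~\ref{Lbundle}(1) we can attach slabs over all the pieces, with any chosen holonomies on the components of $\partial V$ that miss $T$. The result has steps in the same places. Repeat this indefinitely and add a copy of $V$ as a limit leaf. We call this \emph{spiraling along} $V$. A leaf that meets these slabs either meets $\gamma$ or accumulates on $V$. In both cases its closure meets $\gamma$.

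\section{The construction}

\subsection{Step 1: Making the holonomy ascend}

\begin{definition}
A homeomorphism $h$ of $I$ or $\R$ is \emph{ascending} if $h\ge\id$ and $h$ has at most countably many fixed points.

Let $(N,\gamma)\in\mathcal S$, and let $E$ be a set of annuli of $\gamma$. We call $E$ \emph{admissible} if $N$ contains no planar surface whose oriented boundary is a nonempty union of curves in $E$, each oriented like the suture. A foliation of $(N,\gamma)$ is \emph{good for} $E$ if
\begin{enumerate}
\item[(a)] every annulus in $E$ has ascending holonomy, and
\item[(b)] the closure of every leaf meets $\gamma$.
\end{enumerate}
For a disconnected sutured manifold, these terms apply to each component.
\end{definition}

\begin{proposition}\label{Pgood}
If $(N,\gamma)\in\mathcal S$ and $E$ is admissible, then $(N,\gamma)$ has a foliation that is good for $E$.
\end{proposition}

Let $\lambda_1,\dots,\lambda_m$ be the oriented cores of the annuli in $E$. For $z=[T]\in H_2(N,\partial N)$, let $z(\lambda_j)$ be the algebraic number of times that $\lambda_j$ crosses $T$ in the direction of its normal.

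\begin{lemma}\label{Lclass}
If $E$ is admissible and $N$ is not a ball, then there is a nonzero $z\in H_2(N,\partial N)$ with $z(\lambda_j)\le0$ for all $j$.
\end{lemma}

\begin{proof}
Since $N$ is irreducible, $\partial N$ has genus $g\ge1$. Since $H_2(N)=0$, we have $b_1(N)=g$. Suppose that there is no such $z$. By duality of convex cones, the $\lambda_j$ span $H_1(N;\R)$ and satisfy a relation $\sum a_j\lambda_j=0$ with every $a_j>0$.

The $\lambda_j$ are disjoint, so their span in $H_1(\partial N;\R)$ has dimension at most $g$. It therefore has dimension $g$ and maps isomorphically to $H_1(N;\R)$. It follows that the regions of $\partial N\setminus\bigcup\lambda_j$ are planar and that the relation holds in $\partial N$. A 2-chain with boundary $\sum a_j\lambda_j$ assigns weights to the regions, which jump by $a_j$ across $\lambda_j$. A region of largest weight is bounded by curves $\lambda_j$ with their given orientations. Pushing it into $N$ contradicts admissibility.
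\end{proof}

\begin{lemma}\label{Lgroomed}
Let $E$ be admissible. Let $(N,\gamma)\overset{T}{\rightsquigarrow}(N',\gamma')$ be a taut decomposition along a groomed surface without closed components, whose class $z$ satisfies $z(\lambda_j)\le0$ for all $j$. Then there is an admissible $E'$ in $N'$ such that, if $N'$ has a foliation good for $E'$, then $N$ has one good for $E$.
\end{lemma}

\begin{proof}
If $z(\lambda_j)=0$, then $T$ meets the corresponding annulus only in circles, which cut it into annuli of $\gamma'$. Let $E'$ consist of all these annuli. It is admissible because $N'\subset N$.

Given a foliation good for $E'$, spiral along every component of $R(\gamma)$ that meets $T$. In each slab, choose ascending holonomy over the annuli of $E$ with $z(\lambda_j)=0$. Each of these annuli becomes a countable stack of annuli with ascending holonomy, so its holonomy is ascending.

If $z(\lambda_j)<0$, then $T$ crosses the annulus in coherently oriented arcs. Each arc lies in a leaf, which continues through all the slabs at both ends. So the holonomy has no interior fixed point. It moves points up, because $\lambda_j$ crosses this leaf against the transverse orientation. This proves (a).

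Let $X$ be the closure of a leaf. If $X$ meets a slab, then it meets $\gamma$ by Section~\ref{Sspiral}. Otherwise $X\subset N'$, so $X$ meets $\gamma'$. It misses the steps, so it meets $\gamma$. This proves (b).
\end{proof}

A product annulus need not be groomed, and here we may have to enlarge $E$.

\begin{lemma}\label{Lannulus}
Let $E$ be admissible, and let $(N',\gamma')$ be obtained by decomposing along an incompressible product annulus $Z$. Then there is an admissible $E'$ in $N'$ such that, if $N'$ has a foliation good for $E'$, then $N$ has one good for $E$.
\end{lemma}

\begin{proof}
Each component $c$ of $\partial Z$ gives a step, which is an entire annulus of $\gamma'$. Let $V$ be the component of $R(\gamma)$ containing $c$. If $c$ separates $V$, let $P$ be its inner side. Call $c$ \emph{exceptional} if it separates, $P$ is planar, and all other components of $\partial P$ are adjacent to annuli in $E$. There is at least one such other component, because $Z$ is incompressible.

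Let $E'$ consist of $E$ and the steps of the exceptional curves. The suture of such a step is oriented oppositely to $c\subset\partial P$. So a planar surface violating the admissibility of $E'$ could be capped off along these steps by parallel copies of $P$. The result would violate the admissibility of $E$. Hence $E'$ is admissible.

Take a foliation good for $E'$. If $c$ is nonseparating, spiral along $V$, with ascending holonomy over $E$. If $c$ separates, attach a single slab over $P$, which removes the step. We claim that this slab can be given ascending holonomy over $E$. If $c$ is not exceptional, this follows from Lemma~\ref{Lbundle}(1) or (3). If $c$ is exceptional, the holonomy $h$ of the step is ascending. On each interval that it moves, $h$ is conjugate to a translation, so it has ascending roots of every order. Assign a $j$th root of $h$ to each of the $j$ other components of $\partial P$, and apply Lemma~\ref{Lbundle}(2). This gives (a).

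Suppose that the closure $X$ of some leaf misses $\gamma$. Then $X$ misses the spiraling slabs, and it misses any single slab for which $\partial P\ne c$. If $\partial P=c$, we build the slab by Lemma~\ref{Lbundle}(3). Its interior leaves then accumulate on $R(\gamma)$, so $X$ can meet it only in $P\times\{0\}$.

By (b) for $N'$, the set $X$ meets a step. So it contains $P\times\{0\}$ for a slab of the last kind. It then contains $Z$, and the slab at the other end of $Z$ must be of the same kind. Thus $Z$ lies in a closed leaf. One slab joins the positive side of this leaf to $R_+(\gamma)$, and the other joins its negative side to $R_-(\gamma)$. Since $\partial N$ is connected, the leaf is nonseparating. This contradicts $H_2(N)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pgood}]
If $N=P\times I$ is a product, admissibility implies that $P$ has positive genus or that some annulus is not in $E$. Then Lemma~\ref{Lbundle} gives the foliation.

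In general, we use induction on $r(N)$. By Theorem~\ref{TJuhasz}(1) and repeated use of Lemma~\ref{Lannulus}, we may assume that $N$ is reduced. We may also assume that it is not a product, and hence not a ball. If $N$ is not horizontally prime, let $T$ be the horizontal surface of Theorem~\ref{TJuhasz}(2). Otherwise, let $T$ be the groomed surface given by Theorem~\ref{TGabai} for a class as in Lemma~\ref{Lclass}. In either case the pieces have smaller $r$, and Lemma~\ref{Lgroomed} completes the induction.
\end{proof}

\subsection{Step 2: Removing the longitudinal circles}

Let $M$ be as in Theorem~\ref{Tmain}. Choose a connected incompressible norm-minimizing surface $S$, with coherently oriented boundary, that generates $H_2(M,\partial M)$. It has positive genus. Write $\partial M=S^1\times(\R/\Z)$, where the first factor $\lambda$ is oriented like $\partial S$ and the second factor $\mu$ crosses $S$ positively. We call the circles $\{*\}\times\R/\Z$ \emph{vertical}.

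A foliation of $\partial M$ transverse to the vertical circles has a holonomy $F\colon\R\to\R$ along $\lambda$, which commutes with $x\mapsto x+1$. The fixed points of $F$, taken modulo $\Z$, correspond to the closed leaves of slope $\lambda$. We call these leaves \emph{longitudinal circles}.

\begin{definition}
A foliation of $M$ is \emph{good} if
\begin{enumerate}
\item[(a)] it meets $\partial M$ transversely in such a foliation, with $F$ ascending, and
\item[(b)] the closure of every leaf meets $\partial M$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{Lstart}
$M$ has a good foliation with a compact leaf $L_0$ whose boundary components are isolated among the longitudinal circles.
\end{lemma}

\begin{proof}
Decomposing $M$ along $S$ gives a connected taut sutured manifold $(N,\gamma)$. It has connected complement in the rational homology sphere $M(\mu)$, so $H_2(N)=0$. The set of all its annuli is admissible because $M$ has positive genus. Foliate $N$ by Proposition~\ref{Pgood}. Between the two copies of $S$, insert two foliated bundles $S\times I$ whose boundary holonomies move every interior point up. Let $L_0$ be their common leaf.
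\end{proof}

We will remove the longitudinal circles by two operations, one for noncompact leaves and one for compact leaves.

A \emph{spiral annulus} is an embedded annulus in $\Int M$, transverse to the foliation, such that one boundary circle lies in a leaf, the other is a transversal, and all other leaves of the annulus spiral toward the first circle. A \emph{tail} is an embedded strip $[0,\infty)\times J$, with each $[0,\infty)\times\{t\}$ in a leaf, made of two parts. The first is a transverse rectangle that runs from $\partial M$ to a spiral annulus and meets them only at its ends. The second is a band of spiraling leaves in that annulus. We require the \emph{base} $J=\{0\}\times J$ to lie in a vertical circle.

\begin{lemma}\label{Lshear}
Let $\F$ be a good foliation with a tail, and let $f$ be an increasing homeomorphism of the base $J$, extended by the identity on the rest of its vertical circle. Then $M$ has a foliation satisfying \textup{(b)} with boundary holonomy $f\circ F$. Every compact leaf of $\F$ is a leaf of the new foliation.
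\end{lemma}

\begin{proof}
Cut along the tail and reglue by $\id\times f$. The width of the band tends to zero, so the regluing extends continuously by the identity over the limit circle. It preserves transverse intervals, so we get a foliation of $M$, with holonomy $f\circ F$.

Every new leaf that meets the tail runs along it to $\partial M$. So a closed union of new leaves that misses $\partial M$ is also a closed union of old leaves. This gives (b). Old leaves that meet the tail contain a spiral and are not compact.
\end{proof}

\begin{lemma}\label{Lnoncompact}
Let $\F$ be a good foliation with at least two longitudinal circles. If a longitudinal circle $C$ lies in a noncompact leaf $L$, then $C$ meets the interior of the base of a tail.
\end{lemma}

\begin{proof}
It suffices to find a spiral annulus $Z$ and an arc in $L$ from $C$ to $Z$ that misses $\partial Z$. We then stop the arc where it first meets $Z$, thicken it to a thin transverse rectangle, and continue along $Z$.

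Suppose first that $L$ has a noncompact boundary component. Its two ends spiral toward different longitudinal circles, and one of these, $C'$, is not $C$. Choose a thin annulus in $\partial M$ on the side of $C'$ containing the spiral, and an arc in $L$ from $C$ to the spiral inside this annulus. Pushing the annulus slightly into $M$ gives $Z$.

Otherwise $\overline L\cap\partial M$ is a countable union of longitudinal circles. Then $L$ does not accumulate on itself, since otherwise $\overline L$ would meet a vertical circle in a perfect set. By (b), a minimal set in $\overline L$ meets $\partial M$. It does so in a countable compact family of circles, one of which is isolated. So this minimal set is a compact leaf $L_1$.

Choose finitely many simple closed curves that generate $\pi_1(L_1)$, and a point of $L$ very close to $L_1$. If the holonomies of all the generators fixed this point, then $L$ would be compact. So some generator, suitably oriented, moves it toward $L_1$. The transverse annulus over this generator then contains a spiral annulus $Z$ that meets $L$. The limit circle of $Z$ is not in $L$, because $L$ does not accumulate on itself. A generic arc in $L$ from $C$ to $Z$ therefore misses $\partial Z$.
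\end{proof}

\begin{lemma}\label{Lcompact}
Let $L$ be a compact leaf of a good foliation $\F$. By changes in an arbitrarily small neighborhood of $L$, we can obtain a good foliation $\F'$, with boundary holonomy $F'$, such that
\begin{enumerate}
\item the longitudinal circles of $\F'$ form a closed subset of those of $\F$, containing no component of $\partial L$, and
\item $\F'$ has a tail whose base $[a,b]$ satisfies $F'(a)<b$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (b), $\partial L$ is nonempty. It is coherently oriented, so it consists of longitudinal circles, and $L$ has positive genus. Let $\widehat L$ be the closed surface obtained by capping off $L$.

\smallskip
\noindent\emph{Thickening the leaf.}
On either side of $L$, the holonomy germs of the boundary circles are nontrivial and move no point down. So their product is nontrivial. This product is also the product of the commutators of the handles. Hence both curves of some handle have nontrivial germs on that side.

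We can therefore choose simple closed curves $c_0,c_1\subset L$, independent in $H_1(\widehat L;\R)$, with nontrivial germs on the negative and the positive side respectively. Orient each so that, on its side, there are points arbitrarily close to $L$ that it moves toward $L$. Choose $\sigma\in H^1(\widehat L;\R)$ positive on both curves.

There is an affine action of $\pi_1(L)$ on $\R$ in which each element $g$ has derivative $e^{\sigma(g)}$ and each boundary circle acts by a positive translation. Indeed, $\sigma$ is nonzero on some handle, and the commutator of that handle can be made equal to any translation. Identify $\R$ with the interior of $I$, and replace $L$ by the corresponding foliated bundle $L\times I$. The foliation is still good, and it has no longitudinal circles in $L\times(0,1)$. Both $c_0$ and $c_1$ move points near either end of $I$ toward that end.

\smallskip
\noindent\emph{The tail.}
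In a suitable affine coordinate, the holonomy of $c_0^{-1}$ is $x\mapsto\kappa x$ with $0<\kappa<1$. Join a boundary circle to $c_0$ by an arc. In the coordinate carried along this arc, the boundary holonomy is $x\mapsto x+\delta$ with $\delta>0$. For large $a$ we have $\kappa(a+2\delta)<a$, and then $[a,a+2\delta]$ is the base of a tail. Its spiral annulus, its rectangle, and the boundary arc from $a$ to $a+\delta$ form a compact subset of $L\times(0,1)$. The remaining changes will be made so close to $L\times\partial I$ that they miss this set. This gives (2).

\smallskip
\noindent\emph{Opening $L\times\{0\}$.}
Use a transverse coordinate that vanishes on this leaf, and let $h$ be the holonomy of $c_0$. There are arbitrarily small intervals $J=[u,v]$, with $u<0<v$, such that $h(u)>u$ and $h<\id$ on $(0,v]$. Let $w\le0$ be the least fixed point of $h$ in $J$.

Choose $[y_1,y_2]\subset(0,h(v))$ with $h(y_2)<y_1$, taking $y_1=y_2$ if and only if $w=0$. Define an increasing embedding $h'\colon J\to J$, equal to $h$ near $u$ and $v$, as follows:
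\begin{itemize}
\item on $[y_1,y_2]$, it is an affine copy of $h|_{[w,0]}$;
\item on $[u,y_1)$, it satisfies $h'\ge h$ and $h'>\id$;
\item on $(y_2,v]$, it satisfies $h\le h'<\id$.
\end{itemize}
Then $h'=ghg^{-1}$ for a homeomorphism $g$ of $J$ that is the identity near both ends. To construct $g$, map $[w,0]$ affinely to $[y_1,y_2]$, take the identity on $[u,h(u)]$ and $[h(v),v]$, and extend equivariantly. Moreover, $f=h'h^{-1}$, extended by the identity, is supported in $\Int J$ and satisfies $f\ge\id$ and $f(0)>0$.

Let $m$ be the number of components of $\partial L$. Join them to $c_0$ by disjoint arcs in the leaf, starting on one vertical circle and arriving close together on the same side of $c_0$. For small $J$, these arcs thicken to disjoint transverse rectangles of height $J$, which end on a transverse annulus $Z$ over $c_0$.

Cut along $Z$ and the rectangles. Reglue each rectangle by an $m$th root of $f$ with the same fixed points as $f$, in the direction that raises the boundary holonomy. On the side of $Z$ where the rectangles arrive, the holonomy becomes $fh$ or $f^{-1}h$, according to which side this is. Since $c_0$ is nonseparating, we can choose the side so that it becomes $fh=h'$. Now $g$ induces a fiber-preserving homeomorphism between the two copies of $Z$ that matches their foliations and is the identity near $\partial Z$. Reglue by it.

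The boundary holonomy has only increased, and the fixed points on $\partial L\times\{0\}$ are gone. Every leaf that was changed can follow $Z$ and a rectangle to $\partial M$. So (b) persists, as in Lemma~\ref{Lshear}.

\smallskip
\noindent\emph{Opening $L\times\{1\}$.}
Apply the same construction to $c_1$, with the transverse coordinate reversed. In the original direction, this gives a conjugate $h'\le h$ with $h'(0)<0$. Put $f=hh'^{-1}\ge\id$, and choose the side of $c_1$ on which the holonomy becomes $f^{-1}h=h'$. Again the boundary holonomy increases and the fixed points on this leaf disappear. This proves (1).
\end{proof}

\subsection{The boundary slopes}

\begin{lemma}\label{Lrotate}
Let $F>\id$ be a homeomorphism of $\R$ that commutes with $x\mapsto x+1$, and suppose that $F(a)<b<a+1$. For every sufficiently small $\rho>0$, there is a homeomorphism $f$ of $[a,b]$, extended periodically by the identity, such that $f\circ F$ is conjugate to $x\mapsto x+\rho$ by a homeomorphism commuting with $x\mapsto x+1$.
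\end{lemma}

\begin{proof}
Choose an increasing homeomorphism $\phi$ of $\R$ with $\phi\circ F=\phi+1$. Put $v=F^{-1}(b)$. Since $v>a$, the interval $[v,a+1]$ has length less than $1$. If $\rho\,(\phi(a+1)-\phi(v))<1$, then the restriction of $\rho\phi$ to this interval extends to a homeomorphism $\psi$ of $\R$ with $\psi(x+1)=\psi(x)+1$. The map $G(x)=\psi^{-1}(\psi(x)+\rho)$ agrees with $F$ on $F^{-1}([b,a+1])$. So $f=G\circ F^{-1}$ is the identity on $[b,a+1]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Start with the foliation of Lemma~\ref{Lstart}. Let $X$ be the set of longitudinal circles not in $L_0$, viewed as a countable compact subset of $\R/\Z$. If $X\ne\emptyset$, its last nonempty Cantor--Bendixson derivative $X^{(\xi)}$ is finite. Choose a circle $C\in X^{(\xi)}$.

If $C$ lies in a compact leaf, apply Lemma~\ref{Lcompact} away from $L_0$. Otherwise, apply Lemmas~\ref{Lnoncompact} and~\ref{Lshear} with a map $f\ge\id$ that moves the point corresponding to $C$. In both cases the foliation stays good, $L_0$ remains a leaf, and $X$ is replaced by a closed subset that omits $C$. So the pair $(\xi,|X^{(\xi)}|)$ decreases lexicographically. After finitely many operations, $X$ is empty.

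Now apply Lemma~\ref{Lcompact} to $L_0$. We obtain a good foliation with $F>\id$ and with a tail whose base $[a,b]$ satisfies $F(a)<b$. By Lemmas~\ref{Lrotate} and~\ref{Lshear}, for every sufficiently small $\rho>0$ there is a foliation satisfying (b) that is linear on $\partial M$ with slope $\lambda+\rho\mu$. It has no closed leaf, so it is taut.

Finally, reverse the orientation of $M$, keeping the normal orientation of $S$. This reverses $\lambda$ and keeps $\mu$. The same argument then realizes $-\lambda+\rho\mu$ for all small $\rho>0$, and these are the slopes on the other side of $\lambda$.
\end{proof}

\section{Product disks}\label{Sdisk}

Let $k$ be as in Theorem~\ref{Tdisk}, with exterior $M$ and minimal genus Seifert surface $S$. Write $M=N\cup(S\times[0,1])$. Let $D\subset N$ be an essential product disk, meeting $S\times\{0\}$ in the arc $\alpha$ and $S\times\{1\}$ in the arc $\beta$.

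Fix $n\in\{-1,0,1\}$ and one of the two arcs $e$ of $D\cap\partial M$. By twisting the product structure of $S\times[0,1]$ near $\partial S$, we can arrange that $e$ has endpoints $(p,0)$ and $(p,1)$, and that the curve $\eta=e\cup(\{p\}\times[0,1])$ has slope $1/n$. Orient $\alpha$ and $\beta$ to start at $p$. We consider arcs from $p$ up to isotopies of $S$ that fix $p$.

\begin{lemma}\label{Lequal}
If $\alpha$ and $\beta$ are isotopic, then $n=0$ and $k$ is composite.
\end{lemma}

\begin{proof}
The isotopy extends $D$ to an annulus of boundary slope $1/n$ that meets $S$ in $\alpha$. Suppose that this annulus is boundary-parallel. Then $\alpha$ cuts off a subsurface of $S$ that has one boundary circle and lies in a solid torus. Since $S$ is incompressible, this subsurface is a disk, which is a contradiction.

So the annulus is essential. An essential annulus in a knot exterior is either a meridional annulus of a composite knot, or a cabling annulus, whose slope is an integer of absolute value at least $2$ \cite{BZ}.
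\end{proof}

\begin{proposition}\label{Pinterval}
If $\alpha$ and $\beta$ are not isotopic, then every rational slope in one of the two open intervals bounded by $0$ and $1/n$ is realized.
\end{proposition}

\begin{proof}
We may assume that $\beta$ is to the right of $\alpha$ at $p$, since the other case is symmetric. By \cite[Lemma 5.2]{HKM}, there are arcs $\alpha=\alpha_0,\alpha_1,\dots,\alpha_m=\beta$ starting at $p$, each to the right of its predecessor, such that consecutive arcs have disjoint interiors. Every $\alpha_i$ is essential, because an inessential arc lies to one side of all essential arcs. After deleting repetitions, consecutive arcs are not isotopic.

\smallskip
\noindent\emph{The branched surface.}
Take successive levels $S_1,\dots,S_m$ in $S\times[0,1]$. On $S_i$, draw $\alpha_{i-1}$ and $\alpha_i$ disjointly, with the initial point of $\alpha_i$ slightly to the right of that of $\alpha_{i-1}$. For $0<i<m$, join the copies of $\alpha_i$ on $S_i$ and $S_{i+1}$ by a product disk. Extend $D$ in the same way, so that it joins $\alpha_m\subset S_m$ to $\alpha_0\subset S_1$. These disks are traces of isotopies that keep the initial point near $p$.

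Smooth each disk into a ramp that rises as one crosses its arc from left to right. This gives a transversely oriented branched surface $B$. The branch direction points out of the disks. On $S_i$, it points to the right side of $\alpha_{i-1}$ and to the left side of $\alpha_i$. A half sink disk in $S_i$ would therefore show that one of these arcs is inessential, or that they are isotopic. Every sector meets $\partial M$, so there is no sink disk, and $B$ carries no closed surface.

The complementary regions of $B$ are products and the pieces of $N$ cut along $D$. They are taut sutured manifolds with no disk in their horizontal boundary, and they meet $\partial M$ in bigons. A compact surface carried by $B$ has coherently oriented boundary, so it is not a disk or an annulus. Hence $B$ is laminar.

\smallskip
\noindent\emph{The boundary train track.}
The oriented train track $\partial B$ carries the longitude $\ell$, directed to the right at $p$. It also carries $\eta$, by the path that climbs each ramp near $p$ and moves a short distance right on each level. The other ends of the ramps also lie on a closed train path. So $\partial B$ has a strictly positive weight system $w$.

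A class in the open cone spanned by $[\ell]$ and $[\eta]$ remains in that cone after we subtract a small multiple of $[w]$. Thus $\partial B$ fully carries every rational slope $s$ in the corresponding open interval between $0$ and $1/n$. By Theorem~\ref{TLi}, $B$ fully carries a lamination whose boundary consists of circles of slope $s$. As usual, we may assume that it contains $\partial_hN(B)$.

\smallskip
\noindent\emph{Filling the complement.}
Let $N_0$ be $N$ cut along $D$, with a collar of its sutures removed. The completed complement of the lamination is $N_0\cup(Q\times I)$. Here $Q$ is a possibly noncompact surface, every component of which meets $\partial M$. The boundary of $Q$ consists of the sutures of $N_0$ and of coherently oriented circles of slope $s$ in $\partial M$.

The sutures miss $S$, so they are null-homologous in $M$. A curve of slope $s\ne0$ has infinite order in $H_1(M)$. Hence no component of $Q$ is compact. The boundary circles of a connected noncompact surface form part of a free basis of its fundamental group, so their holonomies can be prescribed arbitrarily.

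Foliate $N_0$ by Proposition~\ref{Pgood} with $E=\emptyset$. Extend the foliation over $Q\times I$, with trivial holonomy on $\partial M$. The resulting foliation of $M$ meets $\partial M$ in circles of slope $s$ and has no closed leaf. So it is taut.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tdisk}]
By Lemma~\ref{Lequal}, Proposition~\ref{Pinterval} applies with $n=1$. One of the two intervals bounded by $0$ and $1$ contains the meridian, which is not realized because $S^3$ has no taut foliation \cite{No}. So every rational slope in $(0,1)$ is realized. Taking $n=-1$ gives $(-1,0)$, and the slope $0$ is realized by \cite{G3}.

If $k$ is prime, the proposition also applies with $n=0$. It then gives $(-\infty,0)$ or $(0,\infty)$.
\end{proof}

\end{document}
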